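\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\V}{\mathcal V}
\newcommand{\PP}{\mathcal P}

\begin{document}
\title{Entropy-Independent Density Rates for Higher Rank Abelian Toral Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a hyperbolic, totally irreducible abelian group of automorphisms of $\T^d$ of rank at least two. We prove that every $\epsilon$-separated set with at least $\exp((\log\frac1\epsilon)^{1-c})$ points becomes $(\log\frac1\epsilon)^{-c}$-dense under a ball of radius $O(\log\frac1\epsilon)$ in $G$, where $c>0$ depends only on $G$. A theorem of Z.~Wang requires much larger sets, gives an exponent proportional to their dimension, and assumes that $G$ has maximal rank. We deduce our result from a measure-theoretical one in which both the error and the loss of mass are powers of $\log\frac1\epsilon$. An example shows that the density bound is optimal up to the value of $c$.
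\end{abstract}

\section{Introduction}

\subsection{Background}

Furstenberg \cite{F} proved that a closed subset of the circle invariant under $\times2$ and $\times3$ is finite or everything, and Berend \cite{B} extended this to commuting endomorphisms of $\T^d$. The corresponding statements for measures of positive entropy are due to Rudolph \cite{R} and Johnson \cite{J} on the circle, and to Katok--Spatzier \cite{KS} and Einsiedler--Lindenstrauss \cite{EL} on tori. Bourgain, Lindenstrauss, Michel and Venkatesh \cite{BLMV} made the results on the circle effective, and Wang carried their method to higher dimension.

Throughout, $L=\log\frac1\epsilon$. For $G<SL_d(\Z)$, let $B_G(R)$ be the set of $g\in G$ whose logarithmic Mahler measure $\sum\log^+|\zeta|$, summed over the eigenvalues $\zeta$, is at most $R$. An automorphism is \emph{totally irreducible} if none of its positive powers preserves a nontrivial proper subtorus. An abelian $G$ is \emph{maximal in rank} if it lies in no abelian subgroup of $SL_d(\Z)$ of larger rank.

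\begin{theorem}[Wang {\cite[Theorem 1.7]{W}}]\label{wang}
Let $G<SL_d(\Z)$ be abelian, of rank at least $2$, maximal in rank, and contain a totally irreducible element. There are $c,C>0$ such that, for small $\epsilon$ and $\alpha\ge C\frac{\log\log L}{\log L}$, the set $B_G(CL).E$ is $L^{-c\alpha}$-dense whenever $E\subset\T^d$ is $\epsilon$-separated and $|E|\ge\epsilon^{-\alpha d}$.
\end{theorem}

The factor $\alpha$ in the exponent is also present in \cite{BLMV}. The recent effective estimates of Burton and Juschenko \cite{BJ} on the circle have a similar dependence on entropy. It arises because the Fourier argument uses about $\log L$ consecutive scales, and a set of dimension $\alpha$ supplies only $L^{O(\alpha)}$ points across them.

\subsection{Statement of main results}

We remove this factor, enlarge the range of $\alpha$, and dispense with maximal rank.

\begin{condition}\label{cond}
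$G<SL_d(\Z)$ is abelian, and:

(1) its rank $r$ is at least $2$;

(2) it contains a totally irreducible element;

(3) on each common eigenvector in $\mathbb C^d$, some element of $G$ has an eigenvalue of modulus different from $1$.
\end{condition}

The groups of Theorem \ref{wang} satisfy this condition.

\begin{theorem}\label{topo}
Under Condition \ref{cond} there are effective constants $c,C,\epsilon_0>0$, depending only on $G$, with the following property. If $\epsilon\le\epsilon_0$ and $E\subset\T^d$ is $\epsilon$-separated with
\[|E|\ge\exp(L^{1-c}),\]
then $B_G(CL).E$ is $L^{-c}$-dense.
\end{theorem}

Thus $\alpha$ may be as small as $L^{-c}$, and the exponent does not depend on it. Part (3) of the condition cannot be dropped: an $\epsilon$-net of a short segment through $0$ in an isometric eigenspace has about $1/\epsilon$ points, and its whole orbit stays near $0$.

Theorem \ref{topo} follows from a statement about measures. Write $\|f\|_{\dot H^{(d+1)/2}}^2=\sum_{\xi\in\Z^d}|\xi|^{d+1}|\hat f(\xi)|^2$.

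\begin{theorem}\label{meas}
Under Condition \ref{cond} there are effective constants $c,C,\epsilon_0>0$ and $\theta\in(0,1]$, depending only on $G$, with the following property. Let $\epsilon\le\epsilon_0$, and let $\mu$ be a probability measure on $\T^d$ with $H_\mu(\PP)\ge\alpha dL$ for every finite partition $\PP$ of diameter less than $\epsilon$. Then some $\mu''$ in the convex hull of $B_G(CL).\mu$ dominates a measure $\mu'$ of mass $|\mu'|\ge\theta\alpha-L^{-c}$ such that
\[\Big|\mu'(f)-|\mu'|\int_{\T^d}f\Big|\le L^{-c}\|f\|_{\dot H^{(d+1)/2}}\qquad\text{for all }f\in C^\infty(\T^d).\]
If $G$ is maximal in rank, then $\theta=1$.
\end{theorem}

For comparison, \cite[Theorem 1.9]{W} gives mass $\alpha-\delta$ with error $O(L^{-c\delta})$, and needs $\delta\ge C/\log L$.

A power of $L$ is the correct order in Theorem \ref{topo}, even for sets of almost full dimension.

\begin{proposition}\label{lower}
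Assume Condition \ref{cond} and fix $C\ge1$. There is $c'>0$ such that, for small $\epsilon$, some $\epsilon$-separated set $E$ has $\log|E|\ge dL-O(L/\log L)$ while $B_G(CL).E$ misses the ball of radius $c'(L^{r-1}\log L)^{-1/d}$ about $0$.
\end{proposition}

\begin{remark}
We expect $(r-1)/d$ to be the optimal exponent for sets of any fixed positive dimension, but we do not prove this. Our $c$ is small, and for $\alpha$ near $1$ we do not claim that it exceeds Wang's exponent. Nor do we reach sets with $\log|E|=L^\beta$ for small $\beta$, so the triple logarithm in the single orbit theorem \cite[Theorem 1.10]{W} is not improved.
\end{remark}

\subsection{Organization of paper and notations}

The main step is to write $\mu$, up to a small error, as an average of convolutions of two measures. On average the first factor has the same entropy per unit scale as $\mu$, and the second has small Fourier coefficients wherever the first has coefficients that are not very close to $1$ in modulus. We improve this decomposition by a constant factor each time we shrink the range of scales by a constant factor. After about $\log L$ steps we have gained a power of $L$, and the loss of entropy per unit scale is negligible.

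Sections \ref{boxes} and \ref{windows} set up the entropy estimates, and \S\ref{split} constructs the decomposition. Section \ref{single} converts entropy into upper bounds for Fourier coefficients. The theorems are proved in \S\ref{measres} and \S\ref{topores}, and Proposition \ref{lower} in the appendix. Linear forms in logarithms are not used.

Several ideas come from earlier work. The approximate independence of different Lyapunov directions is a finite-scale form of the product structure of leafwise measures \cite{EK,EL}. Conditionally independent copies are used as in the entropic Balog--Szemer\'edi--Gowers lemma \cite{T}, and averaging over samples to obtain almost periods goes back to Croot and Sisask \cite{CS}. The number-theoretical model and the passage from measures to sets follow \cite{W}. The appendix uses the method of Peres and Schlag \cite{PS}.

Logarithms are natural. Implied constants are effective and depend only on $G$ unless stated otherwise. Characters of $\T^d$ are integer row vectors $\xi$. We put $e(x)=e^{2\pi ix}$, and $\|x\|_\Z$ is the distance to the nearest integer. For real vectors, $\le$, $\vee$ and $\wedge$ are taken coordinatewise. Subsets of $\R^d$ are also regarded as subsets of $\T^d$ by projection.

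\section{Boxes adapted to the action}\label{boxes}

\subsection{Lyapunov exponents}

By \cite[Propositions 2.13 and 2.14]{W}, there is a number field $K$ of degree $d$ and an identification $\R^d=K\otimes\R=\bigoplus_iV_i$ under which $\Z^d$ is a lattice in $K$ and $G$ is a group of units. If $G$ is maximal in rank, it has finite index in the full unit group. Each $V_i$ is $\R$ or $\mathbb C$, of real dimension $d_i$, and $g$ multiplies it by an embedding $\sigma_i(g)$.

We use the norm $|v|=\max|v_i|$, which changes distances only by bounded factors. The torsion of $G$ preserves this norm, so we discard it and identify $G$ with $\Z^r\subset\R^r$.

The maps $\chi_i(g)=\log|\sigma_i(g)|$ extend to linear forms on $\R^r$. By Dirichlet's unit theorem they span the dual space, and $\sum d_i\chi_i=0$. None is zero, by Condition \ref{cond}(3). Using a Euclidean structure on $\R^r$, write
\[\chi_i=\tau_i\ell_{k(i)},\qquad\tau_i>0,\]
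where $\ell_1,\dots,\ell_s$ are distinct unit vectors, viewed also as linear forms. Put $w_k=\sum_{k(i)=k}d_i\tau_i$, and scale the Euclidean structure so that $\sum w_k=1$. Then $\sum w_k\ell_k=0$, so the polytope
\[\Pi=\{y\in\R^r:\ell_k(y)\le1\text{ for all }k\}\]
is bounded. Since $r\ge2$, a vertex $y_*$ of $\Pi$ lies on at least two of the bounding hyperplanes. We number them so that
\begin{equation}\label{vertex}
\ell_1(y_*)=\ell_2(y_*)=1,\qquad\ell_k(y_*)\le1\text{ for all }k.
\end{equation}
This is where higher rank enters the proof.

For $t\in\R^s$ define
\[w(t)=\sum_kw_kt_k,\qquad Q_t=\{v\in\R^d:|v_i|\le e^{-\tau_it_{k(i)}}\text{ for all }i\}.\]
The volume of $Q_t$ is a constant times $e^{-w(t)}$. With $\ell(y)=(\ell_k(y))_k$ we have $w(\ell(y))=0$ and $gQ_t=Q_{t-\ell(g)}$. Let $\one=(1,\dots,1)$, and let $\ee_k$ be the $k$-th coordinate vector divided by $w_k$. Thus $w(\one)=w(\ee_k)=1$.

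\begin{definition}
The \emph{window} with centre $y\in\R^r$ and radius $m>0$ is the vector $W=\ell(y)+m\one$. Note that $w(W)=m$.
\end{definition}

\subsection{Partitions}

\begin{lemma}\label{lattice}
Let $Q=\{v:|v_i|\le R_i\}$ have volume $R$. Every translate of $Q$ contains $O(1+R)$ points of $\Z^d$, and $\T^d$ is covered by $O(1+R^{-1})$ translates of $Q$.
\end{lemma}

\begin{proof}
The units of $K$ that preserve $\Z^d$ have finite index among all units. By Dirichlet's theorem, one of them maps $Q$ to a box whose sides are all comparable to $R^{1/d}$.
\end{proof}

For each $t$, choose a maximal set of points of $\T^d$ no two of which differ by an element of $Q_t$. Choose a Borel partition $\PP_t$ indexed by these \emph{base points}, so that each atom lies in the translate of $Q_t$ by its base point. By volume, a translate of $Q_t$ meets $O(1)$ atoms. Write $[x]_t$ for the atom containing $x$.

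\begin{lemma}\label{atoms}
(i) If $t'\le t$, an atom of $\PP_t$ meets $O(1)$ atoms of $\PP_{t'}$, and an atom of $\PP_{t'}$ meets $O(e^{w(t-t')})$ atoms of $\PP_t$.

(ii) If $w(t\wedge t')\ge0$, the intersection in $\T^d$ of a translate of $2Q_t$ with a translate of $2Q_{t'}$ meets $O(1)$ atoms of $\PP_{t\vee t'}$.
\end{lemma}

\begin{proof}
Part (i) follows by covering one box by translates of the other. In (ii), the intersection is the image of the union over $z\in\Z^d$ of the sets $(p+2Q_t)\cap(p'+z+2Q_{t'})$. Such a set is empty unless $z\in p-p'+4Q_{t\wedge t'}$, which leaves $O(1)$ values of $z$ by Lemma \ref{lattice}. Each of the sets lies in a translate of $4Q_{t\vee t'}$.
\end{proof}

\section{Entropy in windows}\label{windows}

In this section $X$ is a random point of $\T^d$, $Z$ is a random variable with finitely many values, and
\[H(t)=H([X]_t\mid Z).\]
By Lemmas \ref{lattice} and \ref{atoms}(i),
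\begin{equation}\label{lip}
|H(t)-H(t')|=O(1+\|t-t'\|_\infty),\qquad0\le H(t)\le w(t)^++O(1).
\end{equation}
Conditioning on $[X]_{t\wedge t'}$ and using Lemma \ref{atoms} gives
\begin{equation}\label{sub}
H(t\vee t')+H(t\wedge t')\le H(t)+H(t')+O(1)\qquad\text{if }w(t\wedge t')\ge0.
\end{equation}

Fix $\gamma\in(0,\frac14]$ such that $\langle\ell_k,\ell_l\rangle\le1-4\gamma$ for $k\ne l$. The next lemma bounds an increment of $H$ near a large window by the entropy of a small box of any prescribed shape.

\begin{lemma}\label{touch}
Suppose $\|t-\ell(y)-u\one\|_\infty\le\gamma u$, $\|\nu\|_\infty\le\gamma u$ and $w(\nu)\ge0$. For each $k$ there is $y'\in\R^r$ such that $t'=\ell(y')+\nu$ satisfies $t'\le t$ and
\[H(t)-H\big(t-w(\nu)\ee_k\big)\le H(t')+O(1).\]
\end{lemma}

\begin{proof}
To simplify notation take $y=0$. Let $y'=(t_k-\nu_k)\ell_k$. Then $t'_k=t_k$, and for $l\ne k$,
\[t'_l\le(1-4\gamma)(1+2\gamma)u+\gamma u\le(1-\gamma)u\le t_l.\]
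So $t'$ and $t-w(\nu)\ee_k$ have join $t$. Their meet is $t'-w(\nu)\ee_k$, on which $w$ vanishes. Now apply \eqref{sub}.
\end{proof}

Put $N=\lceil8/\gamma\rceil$ and $\eta=\min_kw_k/(5N)$.

\begin{lemma}\label{linear}
Let $W$ be a window of radius $m\ge1$, and let $a=H(W)/m$. Let $b\ge a$ be the supremum of $H(W')/w(W')$ over all windows $W'\le W$ of radius at least $\eta m$. If
\[W-\tfrac m2\one-\eta m(\ee_1+\ee_2)\le t\le W-\tfrac m2\one,\]
then
\[-(b-a)m-O(1)\le H(t)-b\,w(t)\le O(1).\]
\end{lemma}

\begin{proof}
Again take $W=m\one$, and put $D=H-bw$. We have $\|t-\frac m2\one\|_\infty\le\gamma m/8$. Let $(p,q)$ be either $(\frac m4\one,t)$ or $(t,m\one)$. In both cases each coordinate of $q-p$ lies in $[m/5,m]$.

Cut the segment from $p$ to $q$ into $N$ equal steps, and perform each step one coordinate at a time. Every point reached is within $\gamma m/8+m/N\le\gamma m/4$ of some $u\one$ with $u\ge m/4$. Each move adds a vector $v\ee_k$ with $\eta m\le v\le\gamma m/8$. By Lemma \ref{touch} with $\nu=v\one$, the move increases $H$ by at most $bv+O(1)$. There are $Ns$ moves, so $D(q)\le D(p)+O(1)$.

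The lemma follows because $D(\frac m4\one)\le0$ and $D(m\one)=-(b-a)m$.
\end{proof}

\section{Splittings of a measure}\label{split}

We now construct the decomposition described in the introduction. Fix a probability measure $\mu$ on $\T^d$.

\begin{definition}
A \emph{splitting} of order $n$ on a window $W$ is a quadruple of random variables $(Z,X,S,Y)$ such that:

(1) $X,S,Y$ take values in $\T^d$, and $Z$ and $S$ take finitely many values;

(2) $X$ and $S$ are conditionally independent given $Z$;

(3) $Y$ has law $\mu$, and $Y-X-S\in nQ_W$.

\noindent Its \emph{rate} is $H([X]_W\mid Z)/w(W)$. For a character $\xi$ we put
\[\phi_\xi=\E[e(\xi X)\mid Z],\qquad\psi_\xi=\E[e(\xi S)\mid Z],\qquad\V(\xi)=\E\big[|\psi_\xi|^2(1-|\phi_\xi|^2)\big].\]
\end{definition}

Thus $\V(\xi)$ is the mean conditional variance of $\psi_\xi e(\xi X)$ given $Z$. Write $|\xi|_W=\max_{v\in Q_W}|\xi v|$. If $W'\le W$, then $|\xi|_W\le|\xi|_{W'}$, and a splitting on $W$ is also a splitting on $W'$.

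\subsection{Decreasing the variance}

\begin{proposition}\label{step}
Consider a splitting of order $n$ on a window $W$ of radius $m\ge1$, and let $a,b$ be as in Lemma \ref{linear}. There is a window $W'\le W$ of radius $\eta m$, and a splitting of order $n+1$ on $W'$, whose rate is at least
\[b-\frac3\eta(b-a)-O(1/m)\]
and whose variance satisfies, for every $\xi$,
\[\V'(\xi)\le\tfrac45\V(\xi)+O(|\xi|_{W'}).\]
\end{proposition}

\begin{proof}
Let $y$ be the centre of $W$, and put $u=\eta m$. Define
\[t=W-\tfrac m2\one,\qquad t^1=t-u\ee_2,\qquad t^2=t-u\ee_1,\qquad t^0=t^1\wedge t^2,\]
\[W'=\ell\big(y+(\tfrac m2-u)y_*\big)+u\one.\]
By \eqref{vertex}, $W'\le t$ with equality in the first two coordinates. Hence
\begin{equation}\label{corner}
W'\vee t^i=t,\qquad w(W'\wedge t^i)=0\qquad(i=1,2).
\end{equation}
Also $t^1\vee t^2=t$ and $w(t^0)\ge0$. Put $Z_0=(Z,[X]_{t^0})$ and $U_i=[X]_{t^i}$.

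\medskip\noindent\emph{Construction.}
Let $(X^*,S^*,Y^*)$ be a conditionally independent copy of $(X,S,Y)$ given $(Z_0,U_2)$. Let $U_1^*=[X^*]_{t^1}$, and let $\Delta$ be the base point of the atom $[X^*-X]_t$. Set
\[Z'=(Z_0,U_1,U_1^*,\Delta).\]
Keep $X$, and let $(S',Y')$ be $(S,Y)$ or $(S^*+\Delta,Y^*)$ according to an independent fair coin, which is not recorded in $Z'$.

Then $Y'$ has law $\mu$. Since $X^*-X-\Delta\in Q_t\subset Q_{W'}$, we have $Y'-X-S'\in(n+1)Q_{W'}$. Given $Z$, the variables $S$ and $S^*$ have the same law and are independent of $(X,X^*)$. Moreover, $Z'$ is a function of $(Z,X,X^*)$. So $(Z',X,S',Y')$ is a splitting on $W'$, with
\[\psi'_\xi=\tfrac12\big(1+e(\xi\Delta)\big)\psi_\xi.\]

\medskip\noindent\emph{Rate.}
The difference $X^*-X$ lies in $2Q_{t^2}$, and also in a translate of $2Q_{t^1}$ determined by $(U_1,U_1^*)$. By Lemma \ref{atoms}(ii), $\Delta$ has $O(1)$ possible values given $(U_1,U_1^*)$. By \eqref{corner} and Lemma \ref{atoms}, $U_2$ has $O(1)$ possible values given $([X]_{W'},U_1)$. Therefore
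\begin{align*}
H([X]_{W'}\mid Z')&\ge H(U_2\mid Z_0,U_1,U_1^*)-O(1)\\
&\ge H(U_2\mid Z_0)-2I(U_1;U_2\mid Z_0)-O(1)\\
&=H(t^0)+2H(t)-2H(t^1)-H(t^2)-O(1).
\end{align*}
The second line holds because $U_1$ and $U_1^*$ are independent and identically distributed given $(Z_0,U_2)$. The third uses Lemma \ref{atoms}. Since
\[w(t^0)+2w(t)-2w(t^1)-w(t^2)=u,\]
Lemma \ref{linear} bounds the last line below by $bu-3(b-a)m-O(1)$. Dividing by $u$ gives the required rate.

\medskip\noindent\emph{Variance.}
Let $P_i$ be conditional expectation given $(Z_0,U_i)$. Put
\[F=\psi_\xi e(\xi X),\qquad f=F-\E[F\mid Z],\qquad f_i=f-P_if=F-P_iF,\]
so that $\|f\|_2^2=\V(\xi)$. A star denotes the same function evaluated at $(Z,X^*)$. Then
\[\psi'_\xi e(\xi X)=\tfrac12(F+F^*)+O(|\xi|_{W'}).\]
Both $P_1F$ and $(P_1F)^*$ are determined by $Z'$, so subtracting them does not change the conditional variance given $Z'$. All the functions involved are bounded. Hence, up to an error $O(|\xi|_{W'})$, the new variance is at most
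\begin{equation}\label{var}
\big\|\tfrac12(f_1+f_1^*)\big\|_2^2=\tfrac12\|f_1\|_2^2+\tfrac12\|P_2f_1\|_2^2.
\end{equation}

\medskip\noindent\emph{Symmetrization.}
Exchanging the indices $1$ and $2$ gives a second splitting on the same window $W'$, with the same lower bound for the rate. Choose between the two by a fair coin, and record this coin in $Z'$. The rates and the variances are then averaged.

Write $\|P_1f\|_2^2+\|P_2f\|_2^2=z\V(\xi)$. Then $\|f_1\|_2^2+\|f_2\|_2^2=(2-z)\V(\xi)$. The norm $\|P_2f_1\|_2$ is at most $\|f_1\|_2$, and also at most $\|P_1f\|_2+\|P_2f\|_2$; likewise with the indices exchanged. So the average of \eqref{var} and its symmetric counterpart is at most
\[\tfrac14\big(2-z+\min(2-z,4z)\big)\V(\xi)\le\tfrac45\V(\xi).\qedhere\]
\end{proof}

\subsection{Iteration}

Proposition \ref{step} can lose entropy only when some smaller window has a larger rate. Moving to such a window most of the time compensates for the loss.

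\begin{proposition}\label{iterate}
There is $c_1\in(0,1]$ with the following property. Let $W_0$ be a window of radius $m_0\ge2$, and put $a_0=H_\mu(\PP_{W_0})/m_0$. There is a random index $\omega$ with finitely many values, and for each value a window $W_\omega\le W_0$ of radius at least $\sqrt{m_0}$, a splitting of order $O(\log m_0)$ on $W_\omega$ with rate $a_\omega$, and a number $p_\omega\ge0$, such that
\[\E a_\omega\ge a_0-O(m_0^{-1/3}),\qquad\E p_\omega=O(m_0^{-c_1}),\]
\[\V_\omega(\xi)\le p_\omega+O(|\xi|_{W_\omega})\quad\text{for all }\xi.\]
\end{proposition}

\begin{proof}
Start on $W_0$ with $X=Y$ of law $\mu$, with $S=0$ and $Z$ constant. Perform
\[n=\left\lfloor\frac{\log m_0}{2\log(1/\eta)}\right\rfloor\]
steps, each decided by an independent coin. With probability $q=\eta/3$, apply Proposition \ref{step}. Otherwise keep the random variables and pass to a window $W'\le W$, of radius at least $\eta m$, on which the rate is at least $b-1/m$. Let $\omega$ be the sequence of these coins. All radii are at least $\eta^nm_0\ge\sqrt{m_0}$.

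After one step the expected rate is at least
\[b-\frac{3q}\eta(b-a)-O(1/m)=a-O(m_0^{-1/2}).\]
Summing the losses gives the first estimate.

Let $p_\omega=(4/5)^j$, where $j$ is the number of applications of Proposition \ref{step}. Then $\E p_\omega=(1-q/5)^n=O(m_0^{-c_1})$. Initially $\V\le1$. The error terms in the variance bounds are dominated by a geometric series, since $|\xi|_W$ does not decrease along the way. This gives the last estimate.
\end{proof}

\section{Action of a single automorphism}\label{single}

Here we show that a measure with large entropy along an orbit segment cannot have Fourier coefficients very close to $1$ at many times of that segment.

Fix $T\in G$ that is totally irreducible and has $\chi_i(T)\ne0$ for all $i$. Such a $T$ exists. Indeed, for two distinct embeddings $\sigma,\sigma'$ of $K$, the elements $g$ with $\sigma(g)/\sigma'(g)$ a root of unity form a subgroup of infinite index, by Condition \ref{cond}(2). So does each $G\cap\ker\chi_i$, and finitely many such subgroups cannot cover $\Z^r$. Put
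\[\nu_T=(\ell_k(T)^+)_k,\qquad h=w(\nu_T)=\sum_id_i\chi_i(T)^+,\qquad\lambda=\min_i|\chi_i(T)|.\]

\subsection{Spanning by small characters}

\begin{lemma}\label{span}
For each $\delta>0$ there is $C(\delta)$ with the following property. Let $A\ge2$ and $k\ge C(\delta)\log A$. Let $J$ contain at least $\delta k$ elements of an interval of $k$ integers, and for $j\in J$ let $\xi_j$ be a character with $0<|\xi_j|\le A$. Then the vectors $\xi_jT^j$ span $\mathbb Q^d$.
\end{lemma}

\begin{proof}
We show by induction on $p\le d$ that the span $\Lambda$ has dimension at least $p$ when $k\ge C_p(\delta)\log A$. The case $p=1$ is clear. Suppose the claim holds for some $p<d$, and that $\dim\Lambda=p$ although $k/\log A$ is very large.

Cut the interval into $M$ nearly equal parts, where $M$ is large in terms of $\delta$ and $k/\log A$ is large in terms of $M$. Implied constants below do not depend on $M$. The parts in which $J$ has density at least $\delta/2$ contain at least $\delta k/2$ elements of $J$. So two of them have left endpoints $j_1<j_2$ with $j_2-j_1\ge\delta k/4$. By induction, the vectors from either part already span $\Lambda$. Hence $\Lambda T^{-j_1}$ and $\Lambda T^{-j_2}$ are spanned by integer vectors of length $e^{O(k/M)}$.

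Let $\pi$ be a primitive integer vector on the line $\bigwedge^p(\Lambda T^{-j_2})$, and let $\tilde T=\bigwedge^pT$. Then $\pi$ and $\pi\tilde T^{j_2-j_1}$ both have length $e^{O(k/M)}$.

Write $\pi=\sum\pi_\zeta$ according to the eigenvalues $\zeta$ of $\tilde T$. The set of $\zeta$ with $\pi_\zeta\ne0$ is stable under Galois conjugation. If all of them had modulus at most $1$, they would be roots of unity by Kronecker's theorem. Then a power of $T$ would preserve $\Lambda$, contrary to total irreducibility. So $\pi_\zeta\ne0$ for some $\zeta$ with $|\zeta|>1$.

The coordinates of $\pi_\zeta$ lie in a fixed number field, have bounded denominators, and have all conjugates $O(|\pi|)$. Taking norms gives $|\pi_\zeta|\ge e^{-O(k/M)}$. Consequently $|\zeta|^{\delta k/4}\le e^{O(k/M)}$, which is false for large $M$.
\end{proof}

\subsection{Covering a Bohr set}

Fix a small $\rho_0>0$. For an interval $I$ of integers and $\mathcal K\subset\T^d$, let $N_I(\mathcal K)$ be the least number of sets $B$ needed to cover $\mathcal K$, subject to $\operatorname{diam}T^jB\le\rho_0$ for all $j\in I$. For adjacent intervals, $N_{I\cup I'}\le N_IN_{I'}$.

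If $\rho_0$ is small enough and $x,x'$ lie in such a set $B$, then $T$ maps the shortest lift of $T^j(x-x')$ to that of $T^{j+1}(x-x')$ whenever $j,j+1\in I$. So for $I=[0,n)$ the set $B$ lies in a translate of a bounded multiple of $Q_{n\nu_T}$, and meets $O(1)$ atoms of $\PP_{n\nu_T}$. Conversely, translates of a small fixed multiple of $Q_{n\nu_T}$ are admissible sets $B$. Thus $N_I(\T^d)=O(e^{h|I|})$.

\begin{proposition}\label{bohr}
There is a constant $C_2$ with the following property. Let $A\ge2$ and $J\subset[0,n)$. For $j\in J$ let $0<|\xi_j|\le A$ and $\vartheta_j\in\R/\Z$. Then the set
\[\mathcal K=\{x:\|\xi_jT^jx-\vartheta_j\|_\Z\le A^{-C_2}\text{ for all }j\in J\}\]
satisfies $\log N_{[0,n)}(\mathcal K)\le h(n-|J|)+O(\log A)$.
\end{proposition}

\begin{proof}
Put $\delta=\lambda/(20h)\le1/20$, $k=\lceil C_3\log A\rceil$ and $\beta=A^{-C_2}$. We choose large constants in the order $C_3$, $M$, $C_2$. Discarding at most $k$ times, we may assume that $[0,n)$ is a union of blocks of length $k$. Call a block \emph{heavy} if it contains at least $\delta k$ elements of $J$.

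\medskip\noindent\emph{One constraint.}
Let $j\in J$ and $I=[j-k,j+k]$. The box $Q=\{v:|T^iv|\le\rho_0/4\text{ for }|i|\le k\}$ has volume comparable to $e^{-2hk}$ and diameter $O(e^{-\lambda k})$. Take a maximal family of disjoint translates of $Q$ centred in $T^j\mathcal K$. Since we may assume $\beta\le e^{-\lambda k}$, they lie in the set
\[\{x:\|\xi_jx-\vartheta_j\|_\Z=O(Ae^{-\lambda k})\},\]
which has measure $O(Ae^{-\lambda k})$. Their doubles cover $T^j\mathcal K$. For large $C_3$ this gives
\begin{equation}\label{one}
\log N_I(\mathcal K)\le h|I|-\lambda k/2.
\end{equation}

\medskip\noindent\emph{Runs.}
Suppose a heavy block starts at $j$. By Lemma \ref{span}, some $d$ of the vectors $\xi_iT^{i-j}$, with $i\in J$ in this block, are the rows of a nonsingular integer matrix $\Xi$. Its entries are $e^{O(k)}$. For $x,x'\in\mathcal K$, the point $T^j(x-x')$ is then within $e^{O(k)}\beta$ of the finite group $\Xi^{-1}\Z^d/\Z^d$. The nonzero elements of that group are at distance at least $e^{-O(k)}$ from $0$. So there is $C_4$, independent of $M$ and of the large constant $C_2$, such that
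\[\operatorname{dist}(T^jx,T^jx')\le e^{-C_4k}\quad\Longrightarrow\quad\operatorname{dist}(T^jx,T^jx')\le e^{C_4k}\beta.\]
Take $C_2$ so large that $\|T\|^{(M+1)k}e^{C_4k}\beta\le\min(\rho_0,e^{-C_4k})$. Then two points of $\mathcal K$ that are $e^{-C_4k}$-close at the start of a heavy block remain within $\min(\rho_0,e^{-C_4k})$ for the next $(M+1)k$ times.

Scan the blocks from left to right. Begin a \emph{run} at the first unused heavy block, and end it once it includes $M$ consecutive blocks that are not heavy, or when $n$ is reached. By the preceding paragraph, points of $\mathcal K$ that are $e^{-C_4k}$-close at the start of a run $I$ remain $\rho_0$-close throughout it. Hence $\log N_I(\mathcal K)=O(k)$, with a constant independent of $M$. A run that is not cut off by $n$ contains at least $Mk/2$ integers outside $J$. For large $M$, such a run satisfies
\begin{equation}\label{run}
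\log N_I(\mathcal K)\le h|I\setminus J|-(h+1)k.
\end{equation}

\medskip\noindent\emph{Gaps.}
Let $I$ be a maximal interval disjoint from the runs. It contains no heavy block. Choose a maximal family of disjoint intervals $[j-k,j+k]\subset I$ with $j\in J$, and let $q$ be its size. Each element of $J\cap I$ is within $2k$ of a chosen centre, or lies in the first or last block of $I$. Thus $|J\cap I|\le(5q+2)\delta k$. Use \eqref{one} on the chosen intervals and the trivial bound on the at most $q+1$ intervals left over. Since $5\delta h=\lambda/4$ and $k$ is large,
\begin{equation}\label{gap}
\log N_I(\mathcal K)\le h|I|-q\lambda k/2+O(q+1)\le h|I\setminus J|+(h+1)k.
\end{equation}

Every gap, except possibly the first, follows a run satisfying \eqref{run}. Adding \eqref{run} and \eqref{gap}, we are left with an error $O(k)$ from the first gap and the last run.
\end{proof}

Given $n,A\ge2$, put $\kappa=n^{-2}A^{-2C_2}$. Call $j\in[0,n)$ \emph{good} for a random point $X$ if
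\[1-|\E\,e(\xi T^jX)|^2\ge\kappa\qquad\text{whenever }0<|\xi|\le A.\]

\begin{corollary}\label{good}
We have $H([X]_{n\nu_T})\le h\cdot\#\{\text{good }j\}+O(\log A)$.
\end{corollary}

\begin{proof}
Let $J$ be the set of times that are not good. For $j\in J$, choose $\xi_j$ violating the inequality, and choose $\vartheta_j$ so that $\E\,e(\xi_jT^jX-\vartheta_j)$ is real and positive. Then $\E\|\xi_jT^jX-\vartheta_j\|_\Z^2=O(\kappa)$. By Markov's inequality, $X$ lies outside the set $\mathcal K$ of Proposition \ref{bohr} with probability $O(n\kappa A^{2C_2})=O(1/n)$. As $\PP_{n\nu_T}$ has $O(e^{hn})$ atoms, this event contributes $O(1)$ to the entropy. The set $\mathcal K$ meets $O(N_{[0,n)}(\mathcal K))$ atoms, so the proposition applies.
\end{proof}

\section{Measure-theoretical results}\label{measres}

\subsection{From a window to an orbit segment}

\begin{lemma}\label{segment}
Let $X,Z,H$ be as in \S\ref{windows}. Let $n$ be sufficiently large, and let $W$ be a window of radius $m\ge n^2$. There is $g\in G$ such that $\ell(g)+n\nu_T\le W-n\one$ and
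\[H([gX]_{n\nu_T}\mid Z)\ge hn\,\frac{H(W)}m-O(1).\]
\end{lemma}

\begin{proof}
Let $y$ be the centre of $W$. Start at $t=\ell(y)+C_5n\one$, with $C_5$ a large constant. Repeatedly add $hn\,\ee_k$, choosing $k$ so that $t_k-\ell_k(y)$ is smallest, and stop at the last point that is at most $W-2n\one$. There are at most $m/(hn)$ moves, and the last point is within $O(n)$ of $W$.

Each point reached is within $hn/\min_kw_k$ of a window of radius at least $C_5n$. So Lemma \ref{touch} applies to every move with $\nu=n\nu_T$. Together with \eqref{lip}, it gives $y'$ with $\ell(y')+n\nu_T\le W-2n\one$ and
\[H(W)\le O(n)+\frac m{hn}\big(H(\ell(y')+n\nu_T)+O(1)\big).\]
Take $g\in\Z^r$ nearest to $y'$. Since $g$ maps $Q_{\ell(g)+n\nu_T}$ onto $Q_{n\nu_T}$, we have
\[H([gX]_{n\nu_T}\mid Z)=H(\ell(y')+n\nu_T)+O(1).\]
The claim follows because $m\ge n^2$.
\end{proof}

\subsection{Proof of Theorem \ref{meas}}

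Let $L$ be large. We first choose a window $W_0$ such that $\PP_{W_0}$ has diameter less than $\epsilon$.

In general, take $W_0=m_0\one$ with $m_0=(L+O(1))/\min\tau_i$, and put $\theta=d\min\tau_i$. Then $\theta\le\sum d_i\tau_i=1$.

If $G$ is maximal in rank, there are $r+1\ge3$ spaces $V_i$, and $\sum d_i\chi_i=0$ is the only linear relation among the $\chi_i$. So each $\ell_k$ comes from a single $V_i$, and $\ell(\R^r)$ is the whole hyperplane $w=0$. The vector with coordinates $(L+O(1))/\tau_i$ is then a window, of radius $dL+O(1)$. We take it as $W_0$ and put $\theta=1$.

In both cases $W_0$ has radius $m_0=dL/\theta+O(1)$, and the entropy hypothesis gives $a_0\ge\theta\alpha-O(1/L)$.

Apply Proposition \ref{iterate}. Put $n=A=\lceil L^{c_2}\rceil$, where $c_2\le1/5$ is a small constant. For each value of $\omega$, apply Lemma \ref{segment} to the splitting on $W_\omega$, obtaining $g_\omega\in G$. Now sample $\omega$, then the variables $(Z,X,S,Y)$ of the corresponding splitting, and an independent uniform $j\in[0,n)$. Put $g=T^jg_\omega$. Then
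\begin{equation}\label{inside}
\ell(g)\le W_\omega-n\one\le W_0.
\end{equation}
Since $\Pi$ is bounded, this gives $g\in B_G(CL)$. The element $g$ depends only on $(\omega,j)$, and given these $Y$ has law $\mu$. So the law $\mu''$ of $gY$ belongs to the convex hull of $B_G(CL).\mu$.

Let $\mathcal G$ be the event that $j$ is good for the conditional law of $g_\omega X$ given $(\omega,Z)$. Define $\mu'(B)=\mathbb P(\mathcal G\cap\{gY\in B\})$, so that $\mu'\le\mu''$. By Lemma \ref{segment} and Corollary \ref{good},
\[|\mu'|=\mathbb P(\mathcal G)\ge\E a_\omega-O\Big(\frac{\log A}n\Big)\ge\theta\alpha-O(L^{-c_2/2}).\]

Let $0<|\xi|\le A$. By \eqref{inside}, $gQ_{W_\omega}\subset Q_{n\one}$. Hence
\[|\xi g|_{W_\omega}=O(Ae^{-n\min\tau_i})=O(L^{-2}),\]
and $\xi gY=\xi gX+\xi gS+O(1/L)$ modulo $1$. The event $\mathcal G$ is determined by $(\omega,j,Z)$, and on it $1-|\phi_{\xi g}|^2\ge\kappa$. Conditional independence and Cauchy--Schwarz now give
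\begin{align*}
|\widehat{\mu'}(\xi)|&\le\E\big[\mathbf 1_{\mathcal G}|\psi_{\xi g}|\big]+O(1/L)\\
&\le\big(\kappa^{-1}\,\E\V_\omega(\xi g)\big)^{1/2}+O(1/L)=O\big(A^{C_2+1}L^{-c_1/2}\big).
\end{align*}
For small $c_2$ this is at most $A^{-1}$. Using $|\widehat{\mu'}|\le1$ for the remaining frequencies, we obtain
\[\sum_{\xi\ne0}|\widehat{\mu'}(\xi)|^2|\xi|^{-d-1}=O(A^{-1}).\]
By Cauchy--Schwarz again,
\[\Big|\mu'(f)-|\mu'|\int f\Big|=O(A^{-1/2})\,\|f\|_{\dot H^{(d+1)/2}}.\]
The theorem follows with $c=c_2/3$. \qed

\section{Topological results}\label{topores}

\begin{proof}[Proof of Theorem \ref{topo}]
Let $c_0$ be the exponent in Theorem \ref{meas}, and put $c=c_0/(d+3)$. The uniform measure $\mu$ on $E$ has entropy $\log|E|$ for every partition of diameter less than $\epsilon$. So Theorem \ref{meas} applies with $\alpha=L^{-c}/d$.

Given a ball of radius $\rho=L^{-c}$, rescale a fixed bump function to obtain $f\ge0$, supported in the ball, with $\int f=1$ and $\|f\|_{\dot H^{(d+1)/2}}=O(\rho^{-d-1})$. For large $L$,
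\[\mu'(f)\ge\frac\theta dL^{-c}-L^{-c_0}-O\big(L^{-c_0+(d+1)c}\big)=\frac\theta dL^{-c}-O(L^{-2c})>0.\]
Since $\mu'$ is supported on $B_G(CL).E$, this set meets the ball.
\end{proof}

Rational points with denominator $q$ are $1/q$-separated, so we also obtain the following.

\begin{corollary}
Assume Condition \ref{cond}, and let $q$ be large. A $G$-orbit in $q^{-1}\Z^d/\Z^d$ with at least $\exp((\log q)^{1-c})$ points is $(\log q)^{-c}$-dense.
\end{corollary}

\section{Appendix: A bound on the exponent}

\begin{proof}[Proof of Proposition \ref{lower}]
Implied constants may now depend on $C$. Put $\rho=c'(L^{r-1}\log L)^{-1/d}$. For large $L$ we have $\rho\ge1/L$. Let $u=\lceil C_6\log L\rceil$, with $C_6$ large. The shells
\[G_j=\{g:ju\le\max_k\ell_k(g)<(j+1)u\},\qquad0\le j<j_0=O(L/u),\]
cover $B_G(CL)$, and each has $O(uL^{r-1})$ elements.

Fix a cube $F_0$ in the coordinates of $\bigoplus V_i$, small enough to embed in $\T^d$. Take nested dyadic partitions $\mathcal D_j$ of $F_0$, with $\mathcal D_0$ trivial, whose atoms have sides comparable to $e^{-\tau_iju}$ in $V_i$. For $g\in G_j$, let $R_g$ be the union of the atoms of $\mathcal D_{j+2}$ that meet $g^{-1}B(0,\rho)$. If $C_6$ is large, then $gR_g\subset B(0,2\rho)$. In particular $R_g$ has measure $O(\rho^d)$.

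For $j\ge1$ we claim that $R_g$ occupies a proportion $O(\rho^d)$ of every atom $P$ of $\mathcal D_{j-1}$. Some $i$ has $\chi_i(g)\ge\tau_iju$. So the slices of $gP\subset\R^d$ parallel to $V_i$ are cubes of side $R\ge\rho^{-d}$. By Lemma \ref{lattice}, there are $O(R^{d_i}\rho^{d-d_i})$ lattice points within $2\rho$ of a slice. The ball of radius $2\rho$ about each of them meets the slice in measure $O(\rho^{d_i})$. This proves the claim.

Let $F_j$ be $F_0$ with all $R_g$, $g\in G_0\cup\dots\cup G_{j-1}$, removed, and put $F_{-1}=F_{-2}=F_0$. For $j\ge1$ the set $F_{j-2}$ is a union of atoms of $\mathcal D_{j-1}$. Writing $|\cdot|$ for measure, we get for all $0\le j<j_0$
\[|F_j\setminus F_{j+1}|\le O(uL^{r-1}\rho^d)\,|F_{j-2}|\le\tfrac18|F_{j-2}|,\]
provided $c'$ is small. By induction $|F_{j+1}|\ge\frac12|F_j|$. Hence $|F_{j_0}|\ge e^{-O(L/\log L)}$.

Take for $E$ a maximal $\epsilon$-separated subset of $F_{j_0}$. The balls of radius $\epsilon$ about its points cover $F_{j_0}$, which gives the bound on its cardinality. By construction, $B_G(CL).E$ misses $B(0,\rho)$.
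\end{proof}

\end{document}
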